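\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\hC}{\widehat{\mathcal{C}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\pa}{\partial}
\newcommand{\bpa}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Limit polytopes of convex domains in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

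\begin{abstract}
We attach to every properly convex domain in $\RP^n$ a list of projective invariants, the dimensions of certain spaces of $L^2$ harmonic forms defined by its affine sphere. They are lower semicontinuous, they are all finite exactly when the domain is a polytope, and in that case they form the toric $g$-vector of the dual polytope. We deduce that the toric $g$-vector is lower semicontinuous under Hausdorff limits. We also show that the limit polytopes of a sequence of convex projective structures on a closed $2k$-manifold $M$ satisfy $\sum g_k\leq\binom{2k+1}{k}|\chi(M)|$, and that equality is reached when all limit domains are polytopes.
\end{abstract}

\maketitle

\section{Introduction}

An open subset of $\RP^n$ is \emph{properly convex} if it is bounded and convex in a suitable affine chart. Given a sequence of such domains, one can move each of them by a projective transformation and ask which Hausdorff limits arise. For $n=2$ the answer is governed by a holomorphic cubic differential, the Pick differential of the affine sphere over the domain. Dumas and Wolf \cite{DW} showed that the domain is a polygon with $m+3$ sides precisely when this differential is a polynomial of degree $m$ on $\mathbb{C}$. Nie \cite{Nie} showed that when the zeros move apart, a zero of multiplicity $m$ produces a regular $(m+3)$-gon in the limit. On a closed surface $S$ there are $3|\chi(S)|$ zeros, so the topology controls the limit polygons. Cubic differentials are also the basis of the finer descriptions of degenerating convex projective surfaces in \cite{OT,LTW}.

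For $n\geq3$ there is no holomorphic differential. The purpose of this paper is to find what replaces the number of its zeros. The answer involves Stanley's \emph{toric $g$-vector} $(g_k(P))_{0\leq k\leq n/2}$ of a polytope $P$, a list of linear combinations of its flag numbers recalled in \S\ref{sub_toric}. For a polygon with $m+3$ sides, $g_1=m$. In \S\ref{sec_hodge} we use the affine sphere to define, for every properly convex domain $\Omega\subset\RP^n$, numbers
$$
\gamma_k(\Omega)\in\{0,1,2,\dots,\infty\},\qquad 0\leq k\leq n/2,
$$
as dimensions of spaces of primitive $L^2$ harmonic forms. Below, polytopes are open and of full dimension, and $P^*$ is the dual of $P$.

\begin{thmx}\label{thmA}
Let $n\geq2$.
\begin{enumerate}
\item Each $\gamma_k$ is projectively invariant and lower semicontinuous: if $\Omega_i$ converges to a properly convex domain $\Omega$, then $\gamma_k(\Omega)\leq\liminf\gamma_k(\Omega_i)$.
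\item If $P$ is a polytope, then $\gamma_k(P)=g_k(P^*)$.
\item If $\gamma_1(\Omega)<\infty$, then $\Omega$ is a polytope.
\end{enumerate}
\end{thmx}

For $n=2$, parts (2) and (3) say that $\gamma_1$ is the degree of the Pick differential when the latter is a polynomial, and is infinite otherwise. In general the theorem has a consequence in which no analysis appears.

\begin{corx}\label{corB}
Let $P_i$ and $P$ be polytopes in $\RP^n$. If $a_i(P_i)$ converges to $P$ for some projective transformations $a_i$, then $g_k(P)\leq\liminf g_k(P_i)$ for every $k\leq n/2$.
\end{corx}

Semicontinuity of the face numbers is classical \cite{EGK}, but the $g_k$ are sums with mixed signs, and even their nonnegativity is a deep theorem of Stanley \cite{Sta} for rational polytopes and Karu \cite{Kar} in general. We do not use that theorem; part (2) gives an analytic proof of it. The behavior of $g_k$ along convergent sequences was first studied by Kalai \cite{Kal}. His conjecture that $g_k\to\infty$ when $k\geq1$ and the limit is a smooth body is proved in \cite{ANS,ABN}. His monotonicity conjecture, proved in \cite{BM,Bra}, is the case of Corollary \ref{corB} in which one polytope is degenerated projectively to the join of a face and the corresponding quotient. We know of no earlier proof of Corollary \ref{corB} in general.

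We turn to closed manifolds. Let $M_i=\Omega_i/\Gamma_i$ be a sequence of properly convex projective structures on a closed manifold $M$. A sequence of points $x_i\in M_i$ has \emph{limit domain} $\Omega$ if, for suitable lifts $\tilde x_i$ and projective transformations $a_i$, the domains $a_i(\Omega_i)$ converge to $\Omega$ and the points $a_i(\tilde x_i)$ converge to a point of $\Omega$. By Benz\'ecri's theorem \cite{Ben}, every sequence of points has a limit domain along a subsequence. Sequences $(x^1_i),\dots,(x^m_i)$ are \emph{separated} if their mutual Hilbert distances in $M_i$ tend to infinity.

\begin{thmx}\label{thmC}
Let $M$ be closed of dimension $2k\geq2$, and let $(M_i)$ be as above.
\begin{enumerate}
\item If polytopes $P_1,\dots,P_m$ are the limit domains of separated sequences of points, then
\begin{equation}\label{eq_main}
\sum_{j=1}^m g_k(P_j)\leq\binom{2k+1}{k}\,|\chi(M)|.
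\end{equation}
\item If every limit domain along every subsequence is a polytope, then along some subsequence there is a separated family for which equality holds in \eqref{eq_main}.
\end{enumerate}
\end{thmx}

For $k=1$, the equality is the count of zeros of a cubic differential, and it is realized by the rays studied in \cite{Nie}. In \S\ref{sec_reflection} we exhibit equality for $k=2$ by a direct computation with a reflection group, whose limit polytopes include the $24$-cell. The statement does not mention affine spheres, and we are not aware of an earlier topological bound on limit polytopes in dimension greater than two.

All three results rest on spectral gaps which do not depend on the domain. In \S\ref{sec_hodge}, the affine sphere makes the product of $\Omega$ with a torus into a complete K\"ahler manifold, and we show that the Laplacian on invariant $(p,q)$-forms is uniformly invertible for $p\neq q$. This turns $\gamma_k$ into a Morse index, so it is semicontinuous. In \S\ref{sec_polytopes}, an Euler characteristic computation along the faces of a polytope reproduces Stanley's recursion. In \S\ref{sec_closed}, a second gap lets us transplant harmonic forms between limit polytopes and the manifold.

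Several of the tools are borrowed. Gromov \cite{Gro1} studied convex sets through torus-invariant forms on K\"ahler manifolds. Obtaining a gap from a bounded primitive is due to Donnelly--Fefferman \cite{DF} and Gromov \cite{Gro2}; we apply this idea to the second $\mathfrak{sl}_2$-action which exists on semi-flat manifolds \cite{Leu}. Vanishing theorems of Kodaira--Nakano type for Hessian metrics, such as Proposition \ref{prop_nakano}, go back to Shima \cite{Shi}, and Akagawa \cite{Aka} proved $L^2$ versions on convex cones. The induction over faces is modeled on the work on Zucker's conjecture \cite{Zuc,Loo,SS}.

We close with two remarks on the scope of Theorem \ref{thmC}. It concerns only the middle entry of the $g$-vector in even dimensions, because our second gap isolates a single degree only in that case. Also, limit domains need not be polytopes, as a constant sequence shows, so some hypothesis is needed in part (2).

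\section{Preliminaries}\label{sec_prelim}

We write $A\asymp B$ when $A/B$ is bounded above and below by positive constants.

\subsection{Hilbert norm and affine sphere}\label{sub_sphere}
Let $V=\R^{n+1}$ and let $C\subset V$ be an open convex cone over $\Omega$. For $x\in C$ and $v\in V$, put
$$
\|v\|_x=\inf\{s>0\mid sx\pm v\in C\}.
$$
An \emph{affine chart} is a linear form $t$ which is positive on $\overline C\setminus\{0\}$. It identifies $\Omega$ with $C\cap\{t=1\}$ and the tangent spaces of $\Omega$ with $E=\ker t$. If $v\in E$ and $\delta_\pm(x)=\sup\{s\mid x\pm sv\in\Omega\}$, then $\|v\|_x=\max(1/\delta_+,1/\delta_-)$. This is within a factor $2$ of the Finsler norm of the Hilbert metric, which is complete. For $v\in E$, $s\in\R$ and any positive concave function $f$ on $\Omega$, one has
\begin{equation}\label{eq_elementary}
\|v+sx\|_x\asymp\|v\|_x+|s|,\qquad |df_x(v)|\leq f(x)\|v\|_x,
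\end{equation}
the latter wherever $f$ is differentiable.

By the theorem of Cheng and Yau \cite{CY} (see also \cite{Lof}), there is a unique smooth concave function $\rho:C\to(0,\infty)$, homogeneous of degree one and vanishing at $\pa C$, such that the Hessian $G$ of $\psi=-\log\rho$ is positive definite with
$$
\det G=\rho^{-2n-2}.
$$
The level set $\Sigma=\{\rho=1\}$ is the \emph{affine sphere} of $\Omega$. We use the following properties.
\begin{itemize}
\item $(C,G)$ is the Riemannian product $d\psi^2+G_\Sigma$, where $G_\Sigma$ is the Blaschke metric of $\Sigma$.
\item The map $x\mapsto -d\psi_x$ is an isometry from $C$ to the dual cone which sends $\Sigma$ to the dual affine sphere. The inner products on $V$ and $V^*$ at corresponding points are dual to each other.
\item The function $\rho$ depends continuously on $\Omega$ in the topology of local smooth convergence. By Benz\'ecri's compactness theorem, $G_x(v,v)\asymp\|v\|_x^2$ with constants depending only on $n$ \cite[\S3]{BH}.
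\end{itemize}
In an affine chart, let $G_\Omega$ be the restriction of $G$ to $\Omega$, that is, the Hessian of $\psi|_\Omega$, and let $\vartheta\,dx$ be its volume form. By the above and \eqref{eq_elementary}, both $G_\Omega$ and $G_\Sigma$ are comparable to the Hilbert metric, and
\begin{equation}\label{eq_basic}
|d\psi|_{G_\Omega}\leq1,\qquad \vartheta\asymp\rho^{-n-1}.
\end{equation}
Since $\Omega$ is bounded, $G_\Omega$ dominates a multiple of the Euclidean metric.

\subsection{Toric $g$-vector}\label{sub_toric}
Stanley \cite{Sta} defines two polynomials for each polytope $R$ of dimension $n$, starting from $g(\emptyset,\tau)=1$:
\begin{align*}
h(R,\tau)&=\sum_k h_k(R)\tau^k=\sum_{F}(\tau-1)^{n-1-\dim F}g(F,\tau),\\
g(R,\tau)&=\sum_{k\leq n/2}g_k(R)\tau^k,\qquad g_k=h_k-h_{k-1}.
\end{align*}
Here $F$ runs over the proper faces of $R$, including the empty one. For example, $g_1=f_0-n-1$. For $n=4$ one has $g_2=f_{03}-3f_0-3f_3+10$, where $f_i$ counts the $i$-faces and $f_{03}$ the vertex-facet incidences.

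If $F$ is a nonempty proper face of $P$, let $P/F$ be a cross-section of the tangent cone of $P$ along $F$, taken modulo the directions of $F$. The face of $P^*$ corresponding to $F$ is $(P/F)^*$. So the recursion becomes
\begin{equation}\label{eq_stanley}
h(P^*,\tau)=(\tau-1)^n+\sum_{F}(\tau-1)^{\dim F}g\big((P/F)^*,\tau\big),
\end{equation}
with $F$ running over the nonempty proper faces of $P$.

\subsection{$L^2$ complexes}\label{sub_L2}
Consider a Riemannian manifold with a smooth positive measure, and a flat vector bundle with a metric, not necessarily parallel. We complexify all coefficients. The \emph{$L^2$ complex} consists of the bundle-valued forms $\alpha$ such that $\alpha$ and $d\alpha$ are square integrable. It does not change when the two metrics and the measure are changed by bounded factors. Put
$$
\cE(\alpha)=\|d\alpha\|^2+\|d^*\alpha\|^2,\qquad \Delta=dd^*+d^*d.
$$
When the manifold is complete, $\Delta$ is essentially self-adjoint, and smooth compactly supported forms are dense in the domain of $\cE$ \cite[Ch.~VIII]{Dem}.

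\begin{lemma}\label{lem_gap}
Suppose that the manifold is complete and that $\cE(\alpha)\geq c\|\alpha\|^2$, with $c>0$, for all smooth compactly supported forms of degree different from $k$. Then the spectrum of $\Delta$ lies in $\{0\}\cup[c,\infty)$, and the cohomology is $\ker\Delta$, concentrated in degree $k$. Moreover, $\dim\ker\Delta$ is the supremum of the dimensions of spaces of smooth compactly supported $k$-forms on whose nonzero elements $\cE(\alpha)<c\|\alpha\|^2$.
\end{lemma}

\begin{proof}
If a $k$-form $\alpha$ has spectral support in $(0,c)$, then so do $d\alpha$ and $d^*\alpha$. These must vanish, and hence so does $\alpha$. The gap implies that $d$ has closed range, so the cohomology is $\ker\Delta$. A space on which $\cE<c\|\cdot\|^2$ projects injectively to $\ker\Delta$. Conversely, any finite-dimensional subspace of $\ker\Delta$ can be approximated in the domain of $\cE$ by compactly supported forms.
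\end{proof}

\section{Hodge theory of a convex domain}\label{sec_hodge}

Fix $\Omega$ in an affine chart, with affine coordinates $x_j$ and the corresponding basis $\pa_j$ of $E$. For $b\geq0$ we consider two $L^2$ complexes on $(\Omega,G_\Omega)$, both with the measure $\vartheta^b\,dx$:
\begin{itemize}
\item $\cC^p_b(\Omega)$ has coefficients in the trivial flat bundle $\Lambda^pE$, with the metric induced by $G_\Omega$;
\item $\hC^p_b(\Omega)$ has coefficients in the trivial flat bundle $\Lambda^pV$, with the metric induced by $G$.
\end{itemize}
In this section $b=0$, and we omit it. A $q$-form with values in $\Lambda^pE$ is said to have \emph{type} $(p,q)$. The bounded operator
$$
L(\alpha\otimes e)=\sum_j(dx_j\wedge\alpha)\otimes(\pa_j\wedge e)
$$
raises the type by $(1,1)$.

\subsection{Vanishing off the diagonal}

\begin{proposition}\label{prop_purity}
The operators $L$ and $L^*$ commute with $\Delta$. There is $c>0$, depending only on $n$, such that $\cE(\alpha)\geq c\|\alpha\|^2$ for every smooth compactly supported form of type $(p,q)$ with $p\neq q$.
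\end{proposition}

\begin{proof}
The functions $y_j=\pa\psi/\pa x_j$ are global coordinates on $\Omega$. In them, $G_\Omega$ has matrix $G^{jl}=\pa x_j/\pa y_l$, the inverse of $(\pa_j\pa_l\psi)$. On $\Omega\times(\R/\mathbb{Z})^n$ take the complex coordinates $z_j=y_j+i\theta_j$ and the K\"ahler form
$$
\omega=\frac i2\sum G^{jl}dz_j\wedge d\bar z_l=\sum dx_j\wedge d\theta_j.
$$
Its volume form is $dx\,d\theta$. The substitution $dy_J\otimes\pa_I\mapsto d\bar z_J\wedge dz_I$ identifies forms of type $(p,q)$ on $\Omega$ with $\theta$-independent $(p,q)$-forms, and it multiplies squared norms by $2^{p+q}$. It turns $d$ into $2\bpa$, hence $\Delta$ into $2\Delta_{\bpa}$. It turns $L$ into a multiple of $\omega\wedge$, with a sign depending on the degree. The first assertion is therefore a K\"ahler identity.

On $\theta$-independent forms we have
$$
\pa=\frac12\sum dz_j\wedge\frac{\pa}{\pa y_j},\qquad \bpa=\frac12\sum d\bar z_j\wedge\frac{\pa}{\pa y_j}.
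$$
Let $\iota_j$ be the contraction with $\pa/\pa z_j$, and put
$$
N=\sum d\bar z_j\wedge\iota_j,\qquad \iota=\sum y_j\,\iota_j.
$$
The operator $N$ is the derivation which sends $dz_j$ to $d\bar z_j$ and kills $d\bar z_j$. The $dz_j$ and the $d\bar z_j$ have the same real Gram matrix, so $N^*$ is the derivation which sends $d\bar z_j$ to $dz_j$ and kills $dz_j$. It follows that
$$
[N^*,N]=p-q,\qquad [N^*,\bpa]=\pa,\qquad N=2(\bpa\iota+\iota\bpa).
$$
The adjoint of the second identity is $\bpa^*N=N\bpa^*+\pa^*$. The norm of $N$ is bounded in terms of $n$. So is the norm of $\iota$, because $\sum G^{jl}y_jy_l=|d\psi|^2\leq1$.

Suppose that $p>q$. The first identity gives $\|\alpha\|^2\leq\|N\alpha\|^2$, and the other two give
\begin{align*}
\|N\alpha\|^2&=2\langle\iota\alpha,\bpa^*N\alpha\rangle+2\langle\iota\bpa\alpha,N\alpha\rangle\\
&\leq C_n\|\alpha\|\big(\|\bpa^*\alpha\|+\|\pa^*\alpha\|+\|\bpa\alpha\|\big).
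\end{align*}
Since $\Delta_\pa=\Delta_{\bpa}$, each term in the last bracket is at most $\langle\Delta_{\bpa}\alpha,\alpha\rangle^{1/2}$. This proves the estimate for $p>q$. The case $p<q$ follows by complex conjugation.
\end{proof}

By Lemma \ref{lem_gap}, the cohomology of $\cC^k(\Omega)$ is concentrated in degree $k$, where it equals the space $\cH^k$ of $L^2$ harmonic forms of type $(k,k)$. The space $\cH^0$ consists of the constants.

For $2k\leq n$, the operator $L^{n-2k}$ is a pointwise isomorphism from type $(k,k)$ to type $(n-k,n-k)$, with bounded inverse. As it commutes with $\Delta$, we obtain the hard Lefschetz isomorphism $\cH^k\cong\cH^{n-k}$. In particular, $L:\cH^{k-1}\to\cH^k$ is injective with closed range for $2k\leq n+1$, and it is bijective for $2k=n+1$. The orthogonal complement of its range is
$$
\cP^k=\cH^k\cap\ker L^*.
$$

\begin{definition}
For $0\leq k\leq n/2$, put $\gamma_k(\Omega)=\dim\cP^k$.
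\end{definition}

\subsection{Projective invariance and semicontinuity}

\begin{lemma}\label{lem_cone}
For $2k\leq n+1$, the cohomology of $\hC^k(\Omega)$ is $\cP^k$, concentrated in degree $k$. In particular it vanishes when $2k=n+1$.
\end{lemma}

\begin{proof}
At a point $x\in\Omega$ we have $\Lambda^kV=\Lambda^kE\oplus(x\wedge\Lambda^{k-1}E)$. By \eqref{eq_elementary}, this splitting is orthogonal up to bounded factors. Since $d(x\wedge\beta)=x\wedge d\beta+L\beta$, we get an exact sequence of complexes
\begin{equation}\label{eq_ses}
0\to\cC^k\to\hC^k\to\cC^{k-1}\to0
\end{equation}
whose connecting homomorphism is $L:\cH^{k-1}\to\cH^k$. This map is injective, with cokernel $\cP^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}(1)]
A change of affine chart rescales the points of $\Omega\subset C$ by a function which is bounded above and below. It changes Lebesgue measure and the metric on $\Lambda^kV$ by bounded factors, and the metric on $\Omega$ remains comparable to the Hilbert metric. So $\hC^k(\Omega)$ depends only on the cone $C$. By Lemma \ref{lem_cone}, $\gamma_k$ is a projective invariant.

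The nonnegative operators $\Delta$ and $LL^*$ commute, and $LL^*$ has a finite spectrum depending only on $n$. So on forms of type $(k,k)$, the operator $\Delta+LL^*$ has kernel $\cP^k$ and the rest of its spectrum in $[c',\infty)$, where $c'=c'(n)>0$. As in Lemma \ref{lem_gap}, $\gamma_k(\Omega)$ is the supremum of the dimensions of spaces $U$ of smooth compactly supported forms such that
$$
\cE(\alpha)+\|L^*\alpha\|^2<c'\|\alpha\|^2\qquad\text{for all }\alpha\in U\setminus\{0\}.
$$
Let $\Omega_i\to\Omega$. For large $i$, all the domains lie in one affine chart, and $G_{\Omega_i}\to G_\Omega$ smoothly on compact sets. A finite-dimensional $U$ which satisfies the strict inequality for $\Omega$ therefore satisfies it for $\Omega_i$ when $i$ is large.
\end{proof}

\section{Harmonic forms detect polytopes}\label{sec_polytopes}

We first prove Theorem \ref{thmA}(2), keeping track of the weight $\vartheta^b$ for use in \S\ref{sec_closed}. We then prove Theorem \ref{thmA}(3).

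\subsection{Local cohomology along a face}
Let $P$ be a polytope of dimension $n$, and assume that $0\leq bn<1$. For $U$ open in $\overline P$, let $\mathscr C^p_b(U)$ consist of the $\Lambda^pE$-valued forms on $U\cap P$ which, together with their differentials, are square integrable near each point of $U$. This is a complex of sheaves on $\overline P$ with global sections $\cC^p_b(P)$. The sheaves are fine, because smooth functions on the chart have bounded gradient for $G_P$. Since $\vartheta$ is bounded below, $\mathscr C^p_b\subset\mathscr C^p_0$.

At a point of $P$ itself, the stalk cohomology is $\Lambda^pE$ in degree $0$. The other stalks are as follows.

\begin{lemma}\label{lem_stalk}
Let $F$ be a nonempty proper face of codimension $m$, with direction space $E_F$, and let $Q=P/F$. Along the relative interior of $F$, the cohomology sheaves of $\mathscr C^p_b$ are locally constant, with stalk
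$$
\bigoplus_{2j<m}\Lambda^{p-j}E_F\otimes H^\bullet\big(\hC^j_b(Q)\big).
$$
This identification is compatible with the inclusion $\mathscr C^p_b\subset\mathscr C^p_0$.
\end{lemma}

\begin{proof}
Write $E=E_F\oplus W$. Near a point of the relative interior of $F$, the polytope coincides with $E_F\times T$, where $T\subset W$ is the cone over $Q$. Write its points as $(u,e^{-s}x')$ with $x'\in Q$. A basis of neighborhoods is obtained by letting $u$ range over a small box and $s$ over a half-line $(s_0,\infty)$.

If $\ell_1,\ell_2,\dots$ are affine functions defining the facets of $P$, then $\|v\|_x=\max_i|d\ell_i(v)|/\ell_i(x)$. Together with \eqref{eq_elementary}, this shows that on such a neighborhood
$$
G_P\asymp|du|^2+ds^2+G_Q,\qquad \vartheta\asymp e^{ms}\vartheta_Q,\qquad dx\asymp e^{-ms}\,du\,ds\,dx'.
$$
It also shows that $\Lambda^pE=\bigoplus_j\Lambda^{p-j}E_F\otimes\Lambda^jW$ is orthogonal up to bounded factors, and that the norm on $\Lambda^jW$ is comparable to $e^{js}$ times its norm at $x'$. So the $L^2$ complex of the neighborhood is a direct sum over $j$. The $j$-th summand is $\Lambda^{p-j}E_F$ tensored with the $L^2$ complex of the product of the box, the half-line and $Q$. On $Q$ it has the coefficients and measure of $\hC^j_b(Q)$, and on the half-line it has the weight
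$$
e^{\lambda s},\qquad\lambda=2j-m+bm.
$$
Since $0\leq bm<1$, we have $\lambda<0$ exactly when $2j<m$, and $\lambda=0$ only when $b=0$ and $2j=m$.

For a variable $s$ in an interval, consider the usual homotopy operator $K\alpha(s)=\int_{s_1}^s\iota_{\pa_s}\alpha$. Average it over $s_1$ in a bounded subinterval. The result is bounded on $L^2$ if the interval is bounded, and also on the half-line if $\lambda<0$, by Young's convolution inequality. It is a homotopy from the identity to the pull-back of the averaged restriction. This removes the variables $u$, and also the variable $s$ when $\lambda<0$, leaving $\hC^j_b(Q)$.

If $\lambda>0$, the same operator with $s_1=\infty$ is bounded and satisfies $dK+Kd=1$, so the summand is acyclic. If $\lambda=0$, then $2j=\dim Q+1$ and $b=0$, so $\hC^j_b(Q)$ is acyclic by Lemma \ref{lem_cone}. An acyclic Hilbert complex has a bounded contracting homotopy. Applied in the variable $x'$, it contracts the summand. In each case the homotopy formula is first checked on forms which are smooth in $u$ and $s$, and it extends to the whole $L^2$ complex by mollifying in these variables.

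The resulting isomorphisms are induced by pull-back from $Q$. They therefore commute with restriction to smaller neighborhoods centered anywhere on $F$, and with the change of $b$.
\end{proof}

\subsection{The Euler characteristic}

\begin{proposition}\label{prop_polytope}
For a polytope $P$ of dimension $n$, we have $\dim\cH^p(P)=h_p(P^*)$. If $0\leq bn<1$, the inclusion $\hC^p_b(P)\subset\hC^p_0(P)$ induces an isomorphism in cohomology.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. By Lemma \ref{lem_stalk} and the induction hypothesis, $\mathscr C^p_b\subset\mathscr C^p_0$ induces an isomorphism on stalk cohomology. The sheaves are fine, so $\cC^p_b(P)\subset\cC^p_0(P)$ induces an isomorphism in cohomology. The sequence \eqref{eq_ses} is exact for every weight, so the five lemma gives the second assertion.

By Lemmas \ref{lem_stalk} and \ref{lem_cone} and the induction hypothesis, the stalk cohomology of $\mathscr C^p_0$ in degree $j$ along a proper face $F$ has dimension
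$$
\binom{\dim F}{p-j}\,g_j\big((P/F)^*\big).
$$
The open faces are cells, and the cohomology sheaves are constant on each of them. Hence $\cC^p(P)$ has finite-dimensional cohomology. Its Euler characteristic is the sum, over the faces including $P$, of $(-1)^{\dim F}$ times the Euler characteristic of the stalk. By Proposition \ref{prop_purity}, it also equals $(-1)^p\dim\cH^p(P)$. Multiplying by $(-\tau)^p$ and summing over $p$, we obtain
$$
\sum_p\dim\cH^p(P)\,\tau^p=(\tau-1)^n+\sum_F(\tau-1)^{\dim F}g\big((P/F)^*,\tau\big).
$$
This is $h(P^*,\tau)$ by \eqref{eq_stanley}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}(2) and Corollary \ref{corB}]
By hard Lefschetz and Proposition \ref{prop_polytope},
$$
\gamma_k(P)=\dim\cH^k-\dim\cH^{k-1}=g_k(P^*).
$$
If $a_i(P_i)$ converges to $P$, then the dual polytopes converge to $P^*$. The corollary follows by applying Theorem \ref{thmA}(1) to them.
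\end{proof}

\subsection{Proof of Theorem \ref{thmA}(3)}
Forms of type $(1,1)$ are fields of endomorphisms of $E$. The inner product of two real such forms $A$ and $T^\dagger$ is $\int\tr(TA)\,dx$, where $\dagger$ denotes the $G_\Omega$-adjoint. We construct closed forms $A_v$ and coclosed forms $T_f^\dagger$ whose pairing has infinite rank unless $\Omega$ is a polytope. Put the origin of the chart in $\Omega$. Fix an auxiliary Euclidean structure, and let $\nu$ and $dS$ be the unit normal and area measure of $\pa\Omega$. Constants may depend on $\Omega$, $v$ and $f$.

\smallskip\noindent\emph{Closed forms.}
Given $v\in E\setminus\{0\}$, let $\delta_\pm$ be as in \S\ref{sub_sphere}. These functions are positive and concave. Put
$$
\ell=\delta_++\delta_-,\qquad X_v=\frac{\delta_--\delta_+}{\ell}\,v,\qquad A_v=dX_v.
$$
By \eqref{eq_elementary}, $|A_v|\leq C\delta_+\delta_-\ell^{-2}\|v\|_x\leq C/\ell$. Also $\vartheta\geq C^{-1}\|v\|_x\geq C^{-1}/\ell$, so \eqref{eq_basic} gives $\rho\leq C\ell^{1/(n+1)}$. The chord length $\ell$ descends to a positive concave function on the projection $\Omega'$ of $\Omega$ along $v$. It therefore dominates a multiple of the distance to $\pa\Omega'$. For every $\varepsilon>0$ we get
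\begin{equation}\label{eq_Av}
\int_\Omega\rho^{2\varepsilon}|A_v|^2\,dx\leq C\int_{\Omega'}\ell^{-1+2\varepsilon/(n+1)}\,dx'<\infty.
\end{equation}

\smallskip\noindent\emph{Coclosed forms.}
Let $\mu$ be the gauge function of $\Omega$. Let $f$ be smooth away from the origin and homogeneous of degree $0$, with $\int_{\pa\Omega}f\nu\,dS=0$. Define
$$
T(e)=fe+\beta\,df(e)\,x,\qquad\beta=\frac{\mu^{1-n}-1}{n-1}.
$$
For constant $e$, the function $df(e)$ is homogeneous of degree $-1$. So away from the origin,
$$
\dv T(e)=\big(1+(n-1)\beta+d\beta(x)\big)\,df(e)=0.
$$
As $\beta$ vanishes on $\pa\Omega$, the flux of $T(e)$ through $\pa\Omega$ is zero.

Let $\eta$ be a cutoff function which vanishes near the origin and equals $1$ outside a small cube around it. Then $\dv(\eta T(e))$ is bounded, is supported in the cube, and has integral zero. By successive integrations in the coordinates, it is the divergence of a bounded field $S(e)$ supported in the cube, which depends linearly on $e$ and $f$. Put $T_f=\eta T-S$.

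The fields $T_f(e)$ are divergence free, which means that $T_f^\dagger$ is coclosed. Moreover $|T_f|$ is bounded. Indeed, near $\pa\Omega$ we have $\beta\leq C(1-\mu)$, the radial field $x$ has $G_\Omega$-norm at most $C/(1-\mu)$, and $df$ is bounded. By concavity, $\rho$ dominates a multiple of the distance to $\pa\Omega$. Hence $\rho^{-\varepsilon}T_f\in L^2$ for $\varepsilon<1/2$.

\smallskip\noindent\emph{The pairing.}
By \eqref{eq_Av}, the function $\tr(T_fA_v)$ is integrable, and it is the divergence of $T_f(X_v)$. Integrate it over $s\Omega$ and let $s\to1$. The field $X_v$ is bounded. It tends radially to $\pm v$ at the smooth boundary points where $\pm\langle v,\nu\rangle>0$. Thus
\begin{equation}\label{eq_pairing}
\langle A_v,T_f^\dagger\rangle=\int_{\pa\Omega}f\,|\langle v,\nu\rangle|\,dS.
\end{equation}

We claim that this vanishes if $T_f^\dagger$ is orthogonal to $\cH^1$. In that case $T_f^\dagger=d^*Y$ for a closed $L^2$ form $Y$ of type $(1,2)$. Put $\varphi=\min(\varepsilon\psi,R)$, a bounded function with $|d\varphi|\leq\varepsilon$. Proposition \ref{prop_purity} gives
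$$
c\|e^\varphi Y\|^2\leq\cE(e^\varphi Y)\leq2\|e^\varphi T_f\|^2+3\varepsilon^2\|e^\varphi Y\|^2.
$$
Taking $\varepsilon$ small and letting $R\to\infty$, we get $\rho^{-\varepsilon}Y\in L^2$. So $|A_v|\,|Y|$ is integrable by \eqref{eq_Av}. By completeness there are compactly supported cutoff functions $\zeta\to1$ with uniformly bounded gradients. Then
$$
\langle A_v,d^*Y\rangle=\lim\,\langle\zeta A_v,d^*Y\rangle=\lim\,\langle d\zeta\wedge A_v,Y\rangle=0,
$$
as claimed.

Now suppose that $\gamma_1(\Omega)<\infty$, so that $\cH^1$ has finite dimension. By the claim, \eqref{eq_pairing} vanishes for all $v$ and for all $f$ in a subspace of finite codimension. Hence the functions $|\langle v,\nu\rangle|$ span a finite-dimensional subspace of $L^1(\pa\Omega)$. On the unit sphere, the functions $|\langle v,\cdot\rangle|$ span a dense subspace of the even continuous functions \cite[\S3.5]{Sch}. So the surface area measure $\nu_*dS$ has finite support. A convex body is the intersection of its supporting half-spaces with normals in this support \cite[\S\S2.2, 4.5]{Sch}. Thus $\Omega$ is a polytope. \qed

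\section{Limit polytopes of closed manifolds}\label{sec_closed}

In this section $n=2k$. Automorphisms of $\Omega$ are lifted to linear maps of determinant $\pm1$ which preserve $C$.

\subsection{An invariant complex}
Lebesgue measure in a chart is not projectively invariant, so we need another complex. Let $\cD(\Omega)$ be the $L^2$ complex of $(\Sigma,G_\Sigma)$, with its Riemannian measure and with coefficients in $\Lambda^kV$, equipped with the metric induced by $G$. These data descend to every quotient manifold $\Sigma/\Gamma$, where $\Gamma\subset\Aut(\Omega)$.

\begin{proposition}\label{prop_nakano}
On $\Sigma$, and on any such quotient, $\cE(\alpha)\geq\|\alpha\|^2$ for every smooth compactly supported $\Lambda^kV$-valued form of degree $q\neq k$.
\end{proposition}

\begin{proof}
Consider the tube $C+iV$, of complex dimension $2k+1$, with the K\"ahler form $\omega=2i\pa\bpa\psi$. Give the trivial line bundle the metric $e^{-\psi}=\rho$, whose curvature form is $\omega/2$. The Bochner--Kodaira--Nakano identity \cite[Ch.~VII]{Dem} on $(k,r)$-forms reads
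$$
\Delta_{\bpa}=\Delta'+\tfrac12(r-k-1),
$$
where $\Delta'$ is the Laplacian of the $(1,0)$-part of the Chern connection.

As in Proposition \ref{prop_purity}, the $(k,r)$-forms which are invariant under imaginary translations are the $\Lambda^kV^*$-valued $r$-forms on $C$, and $2\Delta_{\bpa}$ becomes $\Delta$. The measure on $C$ is $\rho\det G\,dx=\rho^{-2k}\,\mathrm{vol}_G$. All the operators involved are equivariant under $\Gamma$. Integrating over $C/\Gamma$, we get $\cE\geq(r-k-1)\|\cdot\|^2$ on compactly supported $r$-forms.

Along each ray of $C$, the squared norm on $\Lambda^kV^*$ is proportional to $\rho^{2k}$. This cancels the factor $\rho^{-2k}$ in the measure. So we are dealing with the product of the unweighted de Rham complex of $\R$ and the complex of $\Lambda^kV^*$-valued forms on $\Sigma/\Gamma$. Apply the inequality to $\varphi(\psi)\,d\psi\wedge\alpha$, where $\alpha$ has degree $q$ and $\|\varphi'\|/\|\varphi\|\to0$. We obtain
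\begin{equation}\label{eq_half}
\cE(\alpha)\geq(q-k)\|\alpha\|^2\qquad\text{for $\Lambda^kV^*$-valued $q$-forms.}
\end{equation}

Applied to the dual cone, \eqref{eq_half} proves the proposition for $q>k$. The Hodge star, combined with $G$, is an isometry from $\Lambda^kV$-valued $q$-forms to $\Lambda^kV^*$-valued $(2k-q)$-forms which preserves $\cE$. So \eqref{eq_half} also gives the case $q<k$, after passing to the orientation cover if necessary.
\end{proof}

\begin{lemma}\label{lem_D}
Let $P$ be a polytope of dimension $2k$.
\begin{enumerate}
\item The space of $L^2$ harmonic $k$-forms in $\cD(P)$ has dimension $g_k(P)$.
\item If $g_k(P)>0$, then $\Aut(P)$ is compact.
\item Every bounded $\Lambda^kV$-valued $k$-form $\alpha$ on $\Sigma$ with $d\alpha=d^*\alpha=0$ is square integrable.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Parametrize $\Sigma$ by $x\mapsto x/\rho(x)$, with $x$ in an affine chart. This multiplies squared norms on $\Lambda^kV$ by $\rho^{2k}$, and the Riemannian measure is comparable to $\vartheta\,dx$. By \eqref{eq_basic}, $\rho^{2k}\vartheta\asymp\vartheta^{1/(n+1)}$. So $\cD(P)=\hC^k_{1/(n+1)}(P)$. By Proposition \ref{prop_polytope} and Lemma \ref{lem_cone}, its cohomology in degree $k$ has dimension $g_k(P^*)$. By Proposition \ref{prop_nakano} and Lemma \ref{lem_gap}, this cohomology is the harmonic space. The Hodge star identifies the harmonic spaces of $\cD(P)$ and $\cD(P^*)$, so the dimension is also $g_k(P)$.

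(2) Take an orthonormal basis $(\alpha_j)$ of the harmonic space. The function $\sum|\alpha_j|^2$ is continuous, nonzero, integrable and invariant under $\Aut(P)$. This group acts properly and isometrically on $\Sigma$, so it is compact.

(3) Choose a compact set outside which $\sum|\alpha_j|^2$ has integral at most $1/2$. By the spectral gap, $\cE(\beta)\geq\frac12\|\beta\|^2$ for every $k$-form $\beta$ supported outside this set. Let $\eta$ be a cutoff function which vanishes near this set and equals $1$ outside a larger compact set. Let $r$ be the distance to a base point, and put $\zeta=\eta e^{-\varepsilon r}$.

The Hilbert geometry of a polytope has polynomial volume growth \cite{Ber}, so $\zeta\alpha$ lies in the domain of $\cE$. Hence
$$
\tfrac12\|\zeta\alpha\|^2\leq\cE(\zeta\alpha)=\big\||d\zeta|\,\alpha\big\|^2\leq2\varepsilon^2\|\zeta\alpha\|^2+2\big\||d\eta|\,\alpha\big\|^2.
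$$
Letting $\varepsilon\to0$ shows that $\eta\alpha\in L^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
Let $\cH(M_i)$ be the space of harmonic $k$-forms on $M_i$ with values in the flat bundle $\Lambda^kV$. By Proposition \ref{prop_nakano}, this bundle has no cohomology in the other degrees. Its Euler characteristic is its rank times $\chi(M)$, so
\begin{equation}\label{eq_index}
\dim\cH(M_i)=\binom{2k+1}{k}|\chi(M)|.
\end{equation}

\begin{proof}[Proof of part (1)]
We may discard the polytopes with $g_k=0$. Let $P$ be one of the others, and normalize so that $\Omega_i\to P$ and $\tilde x_i\to x\in P$.

We first show that the injectivity radius of $M_i$ at $x_i$ tends to infinity. By Lemma \ref{lem_D}(2), the elements of $\Aut(P)$ move $x$ by at most some distance $R_0$. Suppose that along a subsequence, a nontrivial element of $\Gamma_i$ moves $\tilde x_i$ by at most $R$. It has infinite order and $\Gamma_i$ acts properly, so one of its powers moves $\tilde x_i$ by a distance in $[R_0+1,R_0+1+R]$. The action of the projective group on pointed domains is proper \cite{Ben}. So these powers subconverge to an automorphism of $P$ which moves $x$ by more than $R_0$, a contradiction.

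By Lemmas \ref{lem_gap} and \ref{lem_D}(1), each $P_j$ carries a space $U_j$ of smooth compactly supported $k$-forms, of dimension $g_k(P_j)$, on whose nonzero elements $\cE(\alpha)<\|\alpha\|^2$. For large $i$, the supports embed in $M_i$, and their images are disjoint because the base points are separated. The affine spheres converge smoothly on compact sets. So the strict inequality holds on the transplanted space $\bigoplus_jU_j$ in $M_i$. Lemma \ref{lem_gap}, applied to $M_i$, gives $\sum_jg_k(P_j)\leq\dim\cH(M_i)$. We conclude by \eqref{eq_index}.
\end{proof}

\begin{proof}[Proof of part (2)]
Consider all subsequences and all separated families along them whose limit polytopes have $g_k>0$, the empty family included. By part (1), one of them maximizes $\sum_jg_k(P_j)$. Suppose that this maximum is less than \eqref{eq_index}.

With $U_j$ as above, there are then forms $\alpha_i\in\cH(M_i)$ which are orthogonal to all the transplanted spaces $U_j$. Normalize them so that $\max|\alpha_i|=1$, attained at $x_i$. Along a subsequence, $(x_i)$ has a limit domain $P$, which is a polytope by hypothesis. By elliptic estimates, the lifts of the $\alpha_i$ subconverge smoothly on compact sets to a nonzero bounded form $\alpha$ on $P$ with $d\alpha=d^*\alpha=0$. By Lemma \ref{lem_D}, $\alpha$ is square integrable and $g_k(P)>0$.

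By maximality, $(x_i)$ cannot be added to the family. So along a subsequence it stays at bounded distance from some $(x^j_i)$, and we may take $P=P_j$. Then $\alpha$ is an $L^2$ harmonic form on $P_j$ which is orthogonal to $U_j$. But $U_j$ projects onto the harmonic space, so $\alpha=0$, a contradiction.
\end{proof}

\section{Limit polytopes of a reflection group}\label{sec_reflection}

We now show that equality occurs in \eqref{eq_main} in dimension four, by computing both sides independently. Let $W$ be the compact hyperbolic Coxeter group with generators $\sigma_0,\dots,\sigma_4$ whose diagram is a pentagon with edge labels $4,3,3,3,3$. Its projective deformations belong to the families studied in \cite{Nie2}.

Fix a basis $\alpha_0,\dots,\alpha_4$ of $V^*$, and let $\sigma_j$ act by $x\mapsto x-\alpha_j(x)v_j$. The Cartan matrix $a_{ij}=\alpha_i(v_j)$ is required to satisfy $a_{ii}=2$ and, for $i\neq j$,
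$$
a_{ij}\leq0,\qquad a_{ij}a_{ji}=4\cos^2(\pi/m_{ij}),
$$
where $m_{ij}$ is the order of $\sigma_i\sigma_j$, with $a_{ij}=0$ when $m_{ij}=2$. Up to diagonal conjugation, it is determined by $t=\prod_i a_{i,i+1}/a_{i+1,i}>0$, with indices modulo $5$. By Vinberg's theory \cite{Vin}, the translates of the simplex $S=\{\alpha_i\geq0\text{ for all }i\}$ tile a properly convex domain $\Omega_t$. Moreover, $wx-x$ is a nonpositive combination of the $v_j$ whenever $x\in S$ and $w\in W$.

\begin{proposition}\label{prop_star}
As $t\to\infty$, the limit domain at each vertex of the tiling is a regular polytope whose reflection group is the stabilizer of that vertex. The distances between distinct vertices tend to infinity.
\end{proposition}

\begin{proof}
Relabel cyclically so that the vertex is opposite to the facet $\alpha_0=0$. Normalize the Cartan matrix so that only $a_{04}$ and $a_{40}$ depend on $t$. Then $a_{04}\to0$ and $a_{40}\to-\infty$. The finite group $W_0=\langle\sigma_1,\dots,\sigma_4\rangle$ converges to a reflection group in which $\sigma_2,\sigma_3,\sigma_4$ fix $\alpha_0$. The diagram of $W_0$ is a path with $\sigma_1$ at one end. So the star $W_0S$ converges to the regular polytope $P$ cut out by the orbit of $\alpha_0$. This gives the lower bound for the limit of $\Omega_t$.

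For the upper bound, define $c_1,\dots,c_4$ by requiring $\sum_{i\geq1}c_ia_{ij}$ to be $1$ for $j=1$ and $0$ for $j=2,3,4$. These numbers are positive, being entries of the inverse of an irreducible Cartan matrix of finite type. For small $\delta>0$, put $f=\alpha_0+\delta\sum c_i\alpha_i$. Then $f(v_j)\leq0$ for $j\geq1$, and $f(v_0)\leq2+\delta c_4a_{40}$ is negative for large $t$. Since $f\geq0$ on $S$, it follows that $f\geq0$ on $\Omega_t$. The same holds for the $W_0$-translates of $f$. Letting $\delta\to0$, we get $\Omega_t\to P$.

All the other vertices lie outside the open star, so they leave every compact subset of $P$. This proves the last assertion.
\end{proof}

The five vertex stabilizers have types $A_4,A_4,B_4,B_4,F_4$, of orders $120$, $120$, $384$, $384$, $1152$. The limit polytopes are simplices for $A_4$, cubes or cross-polytopes for $B_4$, and $24$-cells for $F_4$. By the formula in \S\ref{sub_toric}, their $g_2$ equals $0$, $2$ and $10$ respectively.

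Let $\Gamma\subset W$ be a torsion-free subgroup of finite index $I$, and let $M=\Omega_t/\Gamma$. Summing over the vertices of the tiling of $M$, we find
$$
\sum_jg_2(P_j)=I\left(\frac{2}{384}+\frac{2}{384}+\frac{10}{1152}\right)=\frac{11}{576}\,I.
$$
Counting all the cells of the tiling gives
$$
\chi(M)=I\left(1-\frac52+\frac{49}{24}-\frac{9}{16}+\frac{131}{5760}\right)=\frac{11}{5760}\,I.
$$
Hence $\sum_jg_2(P_j)=\binom52\chi(M)$, which is equality in \eqref{eq_main}.

\end{document}
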